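\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,booktabs}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Lop}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[Semilinear heat equations with arbitrary data]{Global Solvability and
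Nonuniqueness for Every Integrable Datum in Semilinear Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\ge1+2/N$ we prove that every $u_0\in L^1$, on $\R^N$ or on a bounded
domain, is the initial value of a continuum of global solutions of
$u_t-\Delta u=|u|^{p-1}u$ that are continuous in $L^1$ and classical for $t>0$.
Torebek recently obtained local nonuniqueness for bounded data at $p=1+2/N$.
Our result also shows that the question of Brezis and Cazenave, whether some
$L^1$ datum has no local solution, has a negative answer when solutions may
change sign. Positive solutions with zero initial trace approximate every
bounded positive solution, and $\int_0\|u(t)\|_\infty^{p-1}dt<\infty$ is the
optimal growth condition for uniqueness.

On $\R^N$ and below the Sobolev exponent, every datum in $L^q$,
$1<q<N(p-1)/2$, likewise has a continuum of global solutions. Above the Sobolev
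exponent this is false: for $p+1\le q<N(p-1)/2$ the zero datum has only one
solution, and some data have none.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge1$ and $p>1$, and let $\Omega$ be either $\R^N$ or a bounded domain of
class $C^{2,\alpha}$. We study
\begin{equation}\label{eq:main}
\begin{cases}
 u_t-\Delta u=\F(u):=|u|^{p-1}u&\text{in }(0,T]\times\Omega,\\
 u=0&\text{on }(0,T]\times\partial\Omega,\\
 u(0)=u_0\in L^q(\Omega),
\end{cases}
\end{equation}
and we write
\[
 \beta=\frac1{p-1},\qquad q_c=\frac{N(p-1)}2,\qquad p_F=1+\frac2N,\qquad
 p_S=\frac{N+2}{(N-2)_+}.
\]
By the work of Weissler \cite{W80} and of Brezis and Cazenave \cite{BC}, the
problem is locally well posed if $q>q_c$, $q\ge1$, or if $q=q_c>1$. This leaves
the cases $q=1$, $p\ge p_F$, and $1<q<q_c$. In each of them some nonnegative
datum has no nonnegative solution \cite{W80,BC,CZ,LRSV}; sharp thresholds at
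$p=p_F$ are given in \cite{Mi,Hi}.

For the doubly critical case $q=1$, $p=p_F$, Brezis and Cazenave
\cite[Section~7.5]{BC} asked whether some datum has no local solution at all,
whether uniqueness can fail, and whether positivity can be lost (Open
Problems~2, 3 and~4). Torebek \cite{To1} answered the last two questions. He
constructed a positive solution on $\R^N$ with zero initial trace and
$\|u(t)\|_\infty\sim c_N(t\log\frac1t)^{-N/2}$, which is the rate left open by
Miyamoto's uniqueness theorem \cite{Mi}. By gluing finitely many copies of it to
a bounded solution he proved local nonuniqueness for every \emph{bounded} datum
on a bounded domain. That method needs a solution to start from. Whether a datum
without nonnegative solutions has a sign-changing one is noted as a separate
question in \cite{To2}. For $q<q_c$, solvability for general $L^q$ data is
recorded as unknown in \cite{GHLL}.

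We settle existence and uniqueness for all data when $q=1$, for every $p$, and
on $\R^N$ for every $q$ when $p<p_S$.

\subsection*{Notion of solution}
Let $S(t)$ be the Dirichlet heat semigroup on $\Omega$, let $e^{t\Delta}$ be the
one on $\R^N$, and let $G_t$ be the Gauss kernel. We put
$\|f\|_{1,\infty}=\|f\|_1+\|f\|_\infty$.

\begin{definition}\label{def:sol}
An \emph{$L^q$-solution} on $[0,T]$ is a function
$u\in C([0,T];L^q(\Omega))\cap L^\infty_{\rm loc}((0,T];L^\infty(\Omega))$ with
$u(0)=u_0$ that satisfies the equation and the boundary condition classically
for $t>0$. It is \emph{global} if this holds for every $T$. The set of
$L^1$-solutions that are bounded on $(0,T)\times\Omega$, with any datum, is
denoted by $\B_T$.
\end{definition}

This is the class used in \cite{BC,To1}. The $L^1$-solutions that we construct
also satisfy
\begin{equation}\label{eq:mild}
 \F(u)\in L^1((0,T)\times\Omega),\qquad
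 u(t)=S(t)u_0+\int_0^tS(t-s)\F(u(s))\,ds.
\end{equation}

\subsection{Main results}

A \emph{rate} is a nonincreasing function $\omega:(0,\infty)\to(0,\infty)$ such
that $t^{N/2}\omega(t)$ is nondecreasing. Rates with
\begin{equation}\label{eq:div}
 \int_0^1\omega(t)^{p-1}\,dt=\infty
\end{equation}
exist exactly when $p\ge p_F$. An example is
$(t\log\frac1t\log\log\frac1t)^{-\beta}$ for small $t$, continued by a constant.

\begin{theorem}[Every integrable datum]\label{thm:L1}
Let $p\ge p_F$ and let $\omega$ be a rate satisfying \eqref{eq:div}. For every
$u_0\in L^1(\Omega)$, problem \eqref{eq:main} has a continuum of global
$L^1$-solutions. They satisfy \eqref{eq:mild} for every $T$, tend to zero
uniformly as $t\to\infty$, and obey
\begin{equation}\label{eq:rate}
 \|u(t)\|_\infty\le\omega(t)\qquad\text{for all small }t>0.
\end{equation}
\end{theorem}

The next result says that the datum places no restriction on which bounded
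solution is approximately followed for $t>0$.

\begin{theorem}[Density]\label{thm:dense}
Let $p,\omega,u_0$ be as in Theorem~\ref{thm:L1}, let $v\in\B_T$ and let
$0<\eps<T$. There is a continuum of $L^1$-solutions on $[0,T]$ with datum $u_0$
that satisfy \eqref{eq:mild}, \eqref{eq:rate} and
\begin{equation}\label{eq:close}
 \sup_{\eps\le t\le T}\|u(t)-v(t)\|_{1,\infty}\le\eps .
\end{equation}
If $0\le u_0\le v(0)$, they can be chosen positive in $(0,T]\times\Omega$.
\end{theorem}

\begin{corollary}[Optimal uniqueness class]\label{cor:class}
Let $p>1$, let $\omega$ be a rate, and consider $L^1$-solutions with
$\|u(t)\|_\infty=O(\omega(t))$ as $t\downarrow0$. If \eqref{eq:div} fails, each
datum has at most one such solution. If \eqref{eq:div} holds, each datum has a
continuum of them, and each nonnegative datum in $L^1\cap L^\infty$, including
zero, has a continuum of positive ones on some interval.
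\end{corollary}

\begin{remark}[The problems of Brezis and Cazenave]
Theorem~\ref{thm:L1} answers Open Problem~2 in the negative, if no sign is
imposed on the solution. The nonexistence results of \cite{CZ,LRSV} are to be
read as statements about nonnegative solutions. The phenomena in Open
Problems~3 and~4 occur for every datum. For the second, take $v<0$ and
$\eps$ small in Theorem~\ref{thm:dense}. Then $u(T)$ has negative values, and by
comparison so does $u(t)$ for every $t\in(0,T]$. The range $p\ge p_F$ is
optimal, because uniqueness holds for $p<p_F$.
\end{remark}

\begin{theorem}[Every supercritical datum]\label{thm:Lq}
Let $\Omega=\R^N$, $p_F<p<p_S$ and $1<q<q_c$. For every $u_0\in L^q(\R^N)$,
problem \eqref{eq:main} has a continuum of global $L^q$-solutions with
$\sup_{t>0}t^\beta\|u(t)\|_\infty<\infty$.
\end{theorem}

This does not extend to $p>p_S$, which is the same as $q_c>p+1$.

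\begin{theorem}[An energy obstruction]\label{thm:obs}
Let $\Omega=\R^N$ and $p+1\le q<q_c$. The only $L^q$-solution with datum $0$ is
$u\equiv0$. Moreover, some compactly supported $u_0\in L^q(\R^N)$ has no
$L^q$-solution, of any sign, on any interval $[0,T]$.
\end{theorem}

On $\R^N$, the only exponents that these results leave undecided are $p\ge p_S$,
$1<q<p+1$. We do not treat $q>1$ on bounded domains.

\subsection{Ideas of the proofs}

For $p\ge p_F$, an arbitrarily small mass, if concentrated enough, grows by a
fixed factor $1/\vartheta>1$ in an arbitrarily short time. We remove a part $g$
from the datum of a bounded solution and replace it by many such masses, of total
size at most $\vartheta\|g\|_1$. They rebuild $g$ almost at once, so the solution
hardly changes for $t>0$. With $g\approx v(0)-u_0$, this reduces the distance
from the datum to $u_0$ by the factor $\vartheta$. Iteration gives
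Theorem~\ref{thm:dense}, and starting from $v=0$ gives global solutions.

For $q>1$ unlimited concentration is too expensive in $L^q$. We then work on a
geometric sequence of times $t_k$. At time $t_k$, the part of the solution above
a small multiple of $t_k^{-\beta}$ is cancelled, up to high moments, by cores
that have followed the self-similar solution of Haraux and Weissler \cite{HW} and
then decayed. These cores vanish in $L^q$ as $t\downarrow0$. A fixed point
argument makes all the choices consistent, and a convex functional bounds the
number of cores.

\subsection*{Organization of the paper}
Section~\ref{sec:L1} contains the $L^1$ theory. Theorems~\ref{thm:Lq}
and~\ref{thm:obs} are proved in Sections~\ref{sec:Lq} and~\ref{sec:obs}.
Section~\ref{sec:lit} discusses earlier work, and the appendix gathers the facts
about bounded solutions that we use.

\section{Solutions with arbitrary integrable data}\label{sec:L1}

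We fix $p\ge p_F$, $T>0$ and a rate $\omega$ satisfying \eqref{eq:div}. Note that
$\omega(0+)=\infty$. The parameter $a$ tends to zero through integer powers of
$2^N$.

\subsection{Amplification of small masses}

\begin{lemma}\label{lem:amp}
There are $\vartheta\in(0,1)$ and $C$ with the following property. For small $a$
there is a bounded $f\ge0$ with $\int f=a$, supported in a ball of radius
$o(a^{1/N})$ about $0$, such that the solution $\phi$ on $\R^N$ with datum $f$
exists on $[0,T]$ and
\[
 \phi(t)\le2e^{t\Delta}f,\qquad \|\phi(t)\|_\infty\le\tfrac12\omega(t),\qquad
 \int_0^T\|\phi\|_\infty^{p-1}dt\le C,\qquad m:=\int\phi(T)\ge\frac a\vartheta .
\]
\end{lemma}

\begin{proof}
Let $c_1,\kappa>0$ be small constants, fixed below. Let $\omega_j$ be the largest
integer power of $2^N$ not exceeding $c_1\omega(4^{-j})$. Since $\omega$ is a
rate, $\omega_{j+1}/\omega_j\in\{1,2^N\}$. For $a\le\omega_0$ put
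$h_j=\min\{a2^{Nj},\omega_j\}$, $j\ge0$. Then $h_0=a$,
$h_{j+1}/h_j\in\{1,2^N\}$ and $h_j\ge(a/\omega_0)\omega_j$. By \eqref{eq:div}
there is a first $J$ with
\[
 \Sigma:=\sum_{j=0}^J4^{-j}h_j^{p-1}\ge\kappa .
\]
For small $a$ we have $J\ge1$, and so $\Sigma\le(1+2^{N(p-1)})\kappa$.

Define unions $E_j$ of dyadic cubes of side $2^{-j}$ as follows. Let
$E_0=[0,1)^N$. If $h_{j+1}=h_j$, let $E_{j+1}=E_j$. Otherwise keep, in each cube
of $E_j$, only the child at its lowest corner. Then $|E_j|=a/h_j$. Put
$f=h_J\mathbf 1_{E_J}$. For $j\le J$, the mean of $f$ on a dyadic cube of side
$2^{-j}$ is $h_j$ if the cube lies in $E_j$, and zero otherwise. Hence, with
constants depending only on $N$,
\[
 c\,h_j\mathbf 1_{E_j}\le e^{t\Delta}f\le Ch_j
 \qquad(4^{-j-1}\le t\le4^{-j},\ 0\le j\le J).
\]
For other times we use $e^{t\Delta}f\le\min\{h_J,at^{-N/2}\}$. We obtain
\[
 e^{t\Delta}f\le Cc_1\omega(t),\qquad
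 \int_0^T\|e^{t\Delta}f\|_\infty^{p-1}dt\le C\kappa+Ta^{p-1}.
\]
For small $c_1$ and $\kappa$, Lemma~\ref{lem:basic}(a) gives the existence of
$\phi$ and the three upper bounds. Since $\phi\ge e^{t\Delta}f$, and
$h_j\to0$ as $a\to0$ for each fixed $j$,
\[
 m-a=\int_0^T\!\!\int\phi^p\ge ca\sum_{j\le J,\ 4^{-j}\le T}4^{-j}h_j^{p-1}
 \ge\tfrac12c\kappa a .
\]

It remains to locate the support. Fix a power $M$ of $2^N$ and define $j$ by
$a2^{Nj}=M$. As $a\to0$ we have $\omega_j\to\infty$, so $h_j=M$. Also
$\sum_{i\le j}4^{-i}h_i^{p-1}\to0$ by dominated convergence, so $j<J$. Thus $f$
is supported in $E_j=[0,(a/M)^{1/N})^N$, and $M$ is arbitrary.
\end{proof}

\subsection{Replacing a part of the datum}

\begin{proposition}\label{prop:replace}
Let $g\in L^\infty(\Omega)$ have compact support in $\Omega$. There are bounded
functions $\psi_a$, supported in a fixed compact set, nonnegative if $g\ge0$, and
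with $\|\psi_a\|_1\le\vartheta\|g\|_1$, such that the following holds for every
$v\in\B_T$. The solution $v_a$ with datum $v(0)-g+\psi_a$ belongs to $\B_T$ for
small $a$, and as $a\to0$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sup_{\tau\le t\le T}\|v_a(t)-v(t)\|_{1,\infty}\to0$ for every $\tau>0$;
\item $\limsup\int_0^T\|\F(v_a)-\F(v)\|_1\,dt\le\|g\|_1$;
\item $\int_0^T\|v_a\|_\infty^{p-1}dt$ stays bounded, and
$\|v_a(t)\|_\infty\le\omega(t)$ on an interval $(0,\tau_1]$ independent of $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $g\ne0$. Constants may depend on $g$ and $v$, but not on $a$.

\step{Step 1: the positions.}
Take $\phi$ and $m\in[a/\vartheta,2a]$ from Lemma~\ref{lem:amp}. Put
$h=(m/\|g\|_\infty)^{1/N}$ and $K=\lceil h^{-1/2}\rceil$. Divide $\R^N$ into
half-open cubes $Q$ of side $Kh$; each contains $K^N$ points of $h\mathbb Z^N$.
In each $Q$ select $\lfloor|\int_Qg|/m\rfloor\le K^N$ of these points and give
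them the sign of $\int_Qg$. This yields points $x_1,\dots,x_n$ and signs
$\sigma_i$ with $nm\le\|g\|_1$. The rounding errors add up to at most
$Cm(Kh)^{-N}\to0$, and $Kh\to0$. Therefore
\begin{equation}\label{eq:weak}
 m\sum_i\sigma_i\delta_{x_i}\rightharpoonup g .
\end{equation}
With $\phi_i=\phi(\cdot,\cdot-x_i)$, set
\[
 W=\sum_i\sigma_i\phi_i,\qquad \overline W=\sum_i\phi_i,\qquad
 P=\sum_i\sigma_i\phi_i^p,\qquad \psi_a=W(0).
\]
Then $\|\psi_a\|_1\le na\le\vartheta\|g\|_1$, and both $\|\overline W(t)\|_1$ and
$\int_0^T\|P\|_1\,dt$ are at most $\|g\|_1$.

\step{Step 2: the approximate solution.}
Let $Z(t)=S(t)\psi_a+\int_0^tS(t-s)P(s)\,ds$, so that $|Z|\le\overline W$. For
small $a$ the support of $f$ lies in $B_{h/4}$, whence
$\phi(t,x)\le2aG_t(x/2)$ for $|x|\ge h/2$. It follows that
\[
 \sum_{i:\,|x-x_i|\ge h/2}\phi_i(t,x)\le Cah^{-N}\le C.
\]
(For $t\ge h^2$ compare with an integral; for $t\le h^2$ use
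$G_t(x/2)\le Ch|x|^{-N-1}$.) In particular $|W|\le C$ on $\partial\Omega$, and so
$|W-Z|\le C$ in $\Omega$ by the maximum principle. Let $\phi_*$ equal
$\sigma_i\phi_i$ on $B_{h/2}(x_i)$ and zero outside these disjoint balls. We have
shown that
\begin{equation}\label{eq:single}
 |Z-\phi_*|+|P-\F(\phi_*)|\le C,\qquad |\phi_*|\le\overline W\le|\phi_*|+C .
\end{equation}
Consequently $\int_0^T\|\overline W\|_\infty^{p-1}dt\le C$ and
$\int_0^T\!\int\overline W^p\le C$.

The probability measure $m^{-1}(f\,dx\otimes\delta_{t=0}+\phi^p\,dx\,dt)$
concentrates at $(0,0)$ as $a\to0$. Indeed, outside any fixed neighborhood of
this point $\phi\le Ca$, so the integral of $\phi^p$ there is $O(a^p)$. The heat
kernel of $\Omega$ has $L^1$ norm at most one and depends continuously in $L^1$
on its source point and on positive time. So \eqref{eq:weak} gives
\begin{equation}\label{eq:Zlim}
 Z(t)\to S(t)g\quad\text{in }L^1(\Omega)\qquad\text{for each }t\in(0,T].
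\end{equation}

\step{Step 3: the remainder.}
Write $v_a=Z+y$. Then
\[
 y(t)=S(t)(v(0)-g)+\int_0^tS(t-s)R(s)\,ds,\qquad R=\F(Z+y)-P .
\]
By \eqref{eq:single}, $|R|\le C(1+|y|)(1+|y|+\overline W)^{p-1}$. Thus
$Y=1+\|y\|_\infty$ satisfies
\[
 Y(t)\le Y(0)+C\int_0^t\bigl(\|\overline W\|_\infty^{p-1}+Y^{p-1}\bigr)Y\,ds .
\]
As long as $\int_0^tY^{p-1}\le1$, Gronwall's inequality bounds $Y$ independently
of $a$. Hence there is $T_1>0$, independent of $a$, such that $v_a$ exists and
$|y|\le C$ on $[0,T_1]$. On this interval
\begin{equation}\label{eq:vasup}
 \|v_a(t)\|_\infty\le\|\phi(t)\|_\infty+C
 \le\min\{\tfrac12\omega(t),2at^{-N/2}\}+C .
\end{equation}
Where $\overline W\le1$ we have $|R|\le C(|y|+\overline W)$. On the set
$\{\overline W(t)>1\}$, which has measure at most $\|g\|_1$, we have
$|R|\le C\overline W^{p-1}$. H\"older's inequality therefore gives
$\int_0^t\|R\|_1\le C\int_0^t\|y\|_1+Ct^{1/p}$. By Gronwall's inequality
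$\|y\|_1\le C$, and so
\begin{equation}\label{eq:Rsmall}
 \int_0^t\|R\|_1\,ds\le Ct^{1/p}\qquad(t\le T_1).
\end{equation}

\step{Step 4: conclusion.}
We have $v_a(t)-v(t)=Z(t)-S(t)g+\int_0^tS(t-s)(R-\F(v))\,ds$. For fixed
$t\in(0,T_1]$, \eqref{eq:Zlim}--\eqref{eq:Rsmall} give
\[
 \limsup_{a\to0}\|v_a(t)-v(t)\|_1\le Ct^{1/p},\qquad
 \limsup_{a\to0}\|v_a(t)\|_\infty\le C,
\]
with $C$ independent of $t$. So there are $\tau_a\to0$ such that $v_a(\tau_a)$ is
bounded in $L^\infty$ and $\|v_a(\tau_a)-v(\tau_a)\|_1\to0$.
Lemma~\ref{lem:basic}(c) now gives existence on $[0,T]$, assertion (i), and
$\int_{\tau_a}^T\|\F(v_a)-\F(v)\|_1\to0$. On $[0,\tau_a]$ we use $\F(v_a)=P+R$
and \eqref{eq:Rsmall}; this proves (ii). Finally (iii) follows from
\eqref{eq:vasup} and (i).
\end{proof}

\subsection{Iteration}

Fix $u_0\in L^1(\Omega)$ and put $\E(v)=\|v(0)-u_0\|_1$. For $0<\eta<T$ we call
$v'\in\B_T$ an \emph{$\eta$-successor} of $v\in\B_T$ if
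\begin{gather*}
 \E(v')<\vartheta\E(v)+\eta,\qquad \int_0^T\|\F(v')-\F(v)\|_1\,dt<\E(v)+\eta,\\
 \sup_{\eta\le t\le T}\|v'(t)-v(t)\|_{1,\infty}<\eta,\qquad
 \sup_{0<t\le T}\bigl(\|v'(t)\|_\infty-\max\{\omega(t),\|v(t)\|_\infty\}\bigr)<\eta .
\end{gather*}
Successors exist. Choose a set $A\Subset\Omega$, on which $u_0$ is bounded, such
that
\begin{equation}\label{eq:g}
 g=(v(0)-u_0)\mathbf 1_A\quad\text{satisfies}\quad\|v(0)-u_0-g\|_1<\eta/2 .
\end{equation}
By Proposition~\ref{prop:replace}, $v_a$ is an $\eta/2$-successor of $v$ for
small $a$. If $v(0)\ge u_0$, then also $v_a(0)\ge u_0$. By
Lemma~\ref{lem:basic}(b), the four inequalities persist under changes of $v'(0)$
that are small in $L^1\cap L^\infty$.

\begin{lemma}\label{lem:iter}
Let $\G\subset\B_T$, and suppose that each member of $\G$ has two distinct
$\eta$-successors in $\G$ for every $\eta$. Then for $v\in\G$ and $0<\eps<T$
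there is a continuum of $L^1$-solutions with datum $u_0$ that satisfy
\eqref{eq:mild}, \eqref{eq:close}, and $\|u(t)\|_\infty\le2\omega(t)$ for small
$t$. Each is a limit of members of $\G$, uniformly on $[\tau,T]\times\Omega$ for
all $\tau>0$.
\end{lemma}

\begin{proof}
Build a binary tree with root $v$ by giving each vertex of level $n-1$ two
distinct $\eta_n$-successors in $\G$. Take $\eta_1=\eps/2$. Once level $n$ is
built, choose $\eta_{n+1}\le\eta_n/2$ so small that any two siblings of level $n$
differ in $L^1$ by more than $4\eta_{n+1}$ at some time $t\ge\eta_{n+1}$.

Let $(v_n)$ be a branch. From $\E(v_n)\le\vartheta\E(v_{n-1})+\eta_n$ we get
$\sum\E(v_n)<\infty$. So $v_n(0)\to u_0$ in $L^1$, and $\F(v_n)$ is a Cauchy
sequence in $L^1((0,T)\times\Omega)$. By Duhamel's formula $v_n$ converges in
$C([0,T];L^1)$ to some $u$. The third inequality makes the convergence uniform on
$[\tau,T]\times\Omega$ and gives \eqref{eq:close}. Thus $u$ satisfies
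\eqref{eq:mild} and is bounded, hence classical, away from $t=0$. The fourth
inequality gives $\|u(t)\|_\infty\le\max\{\omega(t),\|v(t)\|_\infty\}+\eps$.
Finally $\|u(t)-v_n(t)\|_1\le2\eta_{n+1}$ for $t\ge\eta_{n+1}$, so different
branches have different limits.
\end{proof}

In the next two proofs we apply the lemma with $\omega/2$ in place of $\omega$.

\begin{proof}[Proof of Theorem~\ref{thm:dense} and Corollary~\ref{cor:class}]
Take $\G=\B_T$. A second successor is obtained by adding a small nonnegative bump
to the datum of the first. If $0\le u_0\le v(0)$, take instead
$\G=\{v'\in\B_T:v'(0)\ge u_0\}$. The limits are then nonnegative. We discard
$u\equiv0$ if it occurs. The others are positive, by forward uniqueness from
positive times and the strong maximum principle.

The second half of the corollary follows, with $v$ the bounded solution with
datum $u_0$ in the nonnegative case. If \eqref{eq:div} fails and $u,u'$ are two
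solutions in the class, Lemma~\ref{lem:basic}(b) gives
$\|u(t)-u'(t)\|_1\le C\|u(s)-u'(s)\|_1$ for $0<s<t$, with $C$ independent of $s$.
Let $s\downarrow0$. (This is the argument of \cite{Mi}.)
\end{proof}

\subsection{Global solutions}

\begin{proof}[Proof of Theorem~\ref{thm:L1}]
Let $T=1$. If $\Omega$ is bounded or $p>p_F$, then
$\int_0^\infty\|S(t)|f|\|_\infty^{p-1}dt\le C\|f\|_{1,\infty}^{p-1}$. Apply
Theorem~\ref{thm:dense} with $v=0$ and small $\eps$, and continue from $t=1$ by
Lemma~\ref{lem:basic}(a).

Now let $\Omega=\R^N$ and $p=p_F$, where small data may blow up. With the
notation of Lemma~\ref{lem:zeromass}, let $\G$ consist of all $v\in\B_1$ with
compactly supported datum, $\|v(1)\|_{(1)}<\delta_1$ and $\mu(v(1))=0$. Then
$0\in\G$. The members of $\G$ extend globally, with
$\|v(t)\|_\infty\le Ct^{-(N+1)/2}$ for $t\ge1$ and a common $C$. By
Lemma~\ref{lem:basic}(b), so do their limits. It therefore suffices to verify the
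hypothesis of Lemma~\ref{lem:iter}.

Given $v\in\G$ and $\eta$, choose $g$ as in \eqref{eq:g}. Let $\chi_1,\chi_2$ be
the indicator functions of two disjoint balls. Let $v^s$ and $v_a^s$ be the
solutions with data $v(0)+s\chi_1$ and $v_a(0)+s\chi_1$. As $s\to0$, $v^s\to v$
in $\|\cdot\|_{1,\infty}$ uniformly on $[0,1]$, and $v^s(1)\to v(1)$ in
$\|\cdot\|_{(1)}$. For small $s_0>0$, Lemma~\ref{lem:zeromass} gives
$\pm\mu(v^{\pm s_0}(1))>0$.

Proposition~\ref{prop:replace} applies to $v^{\pm s_0}$ with the same $\psi_a$.
By its part (iii) and Lemma~\ref{lem:basic}(b),
$|v_a^{\pm s_0}(1,x)|\le Ce^{-|x|^2/8}$ uniformly in $a$. Hence
$v_a^{\pm s_0}(1)\to v^{\pm s_0}(1)$ in $\|\cdot\|_{(1)}$. For $|s|\le s_0$ the
solution $v_a^s$ lies between $v_a^{-s_0}$ and $v_a^{s_0}$. Since $\F$ is
increasing, integration of the equation gives
\[
 \int_0^1\|\F(v_a^s)-\F(v_a)\|_1\,dt\le\|v_a^{s_0}(1)-v_a^{-s_0}(1)\|_1 .
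\]
Take first $s_0$ and then $a$ small. Then every $v_a^s$, $|s|\le s_0$, is an
$\eta$-successor of $v$ with $\|v_a^s(1)\|_{(1)}<\delta_1$, and the continuous
function $s\mapsto\mu(v_a^s(1))$ changes sign. A zero of it gives a successor in
$\G$. These properties persist when a small multiple of $\chi_2$ is added to all
the data, and this gives a second one.
\end{proof}

\section{Solutions with arbitrary supercritical data}\label{sec:Lq}

In this section $\Omega=\R^N$, $p_F<p<p_S$ and $1<q<q_c$. We put
\[
 \gamma=\frac N2-\beta>0,\qquad \sigma=\frac N{2q}-\beta>0,\qquad
 \Lop=\Delta+\frac12y\cdot\nabla+\beta,\qquad \jy=(1+|y|^2)^{1/2}.
\]
Fix $\theta$ with $\max\{1/2,2\beta/N\}<\theta<1$, and let
$w(y)=e^{-\theta|y|^2/4}$. Then
\begin{equation}\label{eq:Lw}
 \Lop w=\Bigl(\beta-\frac{\theta N}2-\frac{\theta(1-\theta)}4|y|^2\Bigr)w
 \le-c_0\jy^2w,\qquad c_0>0 .
\end{equation}

\subsection{Cores over a small background}

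We use two known facts. First, for $p_F<p<p_S$ the equation $\Lop U+U^p=0$ has a
positive radial solution with $U(y)=O(e^{-\theta'|y|^2/4})$ for every
$\theta'<1$ \cite{HW,PTW}. The radial equation then shows that $U'<0$ for $r>0$,
and that $U'$ and $U''$ decay in the same way. Second, $\Lop$ is self-adjoint and
bounded above, with compact resolvent, in $\mathcal H=L^2(e^{|y|^2/4}dy)$
\cite{EK}. The next lemma may well be known; we include a proof.

\begin{lemma}\label{lem:spec}
The operator $\A=\Lop+pU^{p-1}$ in $\mathcal H$ has a simple eigenvalue
$\lambda_1>0$ with a positive eigenfunction $\psi_1$. All its other eigenvalues
are at most $-1/2$.
\end{lemma}

\begin{proof}
The top eigenvalue is positive because $\A U=(p-1)U^p$. We have
$\A\partial_jU=-\frac12\partial_jU$ and $U'<0$. So $-1/2$ is the top eigenvalue
in the sector of spherical harmonics of degree one, and higher sectors lie below
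it. The radial function $\beta U+\frac12rU'$ is an eigenfunction with eigenvalue
$-1$. By Sturm's theorem it suffices to show that it has exactly one zero, that
is, that $X(s)=e^{2\beta s}U(e^s)$ has exactly one critical point.

With $c=2\beta(N-2-2\beta)$ we have
\[
 X''+k(s)X'-cX+X^p=0,\qquad k(s)=N-2-4\beta+\tfrac12e^{2s}.
\]
The function $\frac12X'^2-\frac c2X^2+\frac1{p+1}X^{p+1}$ has derivative
$-kX'^2$ and vanishes at $\pm\infty$. Since $k$ is increasing, this function is
nonnegative. At a critical point of $X$ we therefore have
$X^{p-1}\ge c(p+1)/2$, and so $X''=X(c-X^{p-1})<0$, whatever the sign of $c$.
Every critical point is a strict maximum, so there is only one.
\end{proof}

\begin{proposition}[Cores of prescribed mass]\label{prop:core}
There is $C_0$ such that for every $\eta>0$ there is $\delta>0$ with the
following property. Let $\tau_0\le-1/\delta$ and $|m|\le\delta$, and let $B$ be
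bounded and measurable on $[\tau_0,0]\times\R^N$ with
$|B|\le\delta\jy^{2\beta}$. Then the problem
\begin{equation}\label{eq:core}
 v_\tau=\Lop v+\F(B+v)-\F(B),\qquad v(\tau_0)\in\R U,\qquad \int v(0)=m
\end{equation}
has exactly one bounded mild solution on $[\tau_0,0]$, and
\[
 |v(\tau)|\le C_0\min\{1,|m|e^{-\gamma\tau}\}\,w,\qquad
 |v(0)-mG_1|\le\eta|m|e^{-|y|^2/8}.
\]
\end{proposition}

\begin{proof}
All constants are independent of $\tau_0$, $B$ and $m$. By symmetry we may assume
$m\ge0$.

\step{Step 1: a linear estimate.}
Let $|g|\le\jy^2w$; then $g(\tau)$ is bounded in $\mathcal H$. Consider
\[
 \xi_\tau=\A\xi+g,\qquad \xi(\tau_0)=sU,\qquad
 \langle\xi(0),\psi_1\rangle_{\mathcal H}=0,
\]
with $s$ unknown. The last condition means that
$\langle\xi(\tau),\psi_1\rangle=-\int_\tau^0e^{\lambda_1(\tau-\tau')}
\langle g(\tau'),\psi_1\rangle\,d\tau'$, which is bounded. As
$\langle U,\psi_1\rangle>0$, this determines $s$, and $|s|\le C$. By
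Lemma~\ref{lem:spec} the component orthogonal to $\psi_1$ is bounded in
$\mathcal H$ too. Local parabolic estimates give $|\xi|\le C_R$ for $|y|\le R$.
For large $R$, \eqref{eq:Lw} gives $\A w\le-\frac12c_0\jy^2w$ in $|y|\ge R$. The
maximum principle in that region yields $|\xi|\le C_1w$ everywhere.

\step{Step 2: a solution close to $U$.}
The function $U+\xi$ solves the differential equation in \eqref{eq:core} if
\[
 \xi_\tau=\A\xi+\mathcal R(\xi),\qquad
 \mathcal R(\xi)=\F(B+U+\xi)-\F(B)-\F(U)-\F'(U)\xi .
\]
For every $\eta'>0$ we have $|\F'(s+b)-\F'(s)|\le\eta'+C_{\eta'}|b|^{p-1}$ for
$|s|\le U(0)$ and $b\in\R$. Hence $|\partial_\xi\mathcal R|\le\jy^2/(2C_1)$ for
$|\xi|\le r_0w$, provided $r_0$ and $\delta$ are small. The same inequality
shows that
\[
 |\mathcal R(0)|\le U\int_0^1|\F'(B+sU)-\F'(sU)|\,ds\le o(1)\jy^2w
 \qquad(\delta\to0).
\]
By Step~1 and the contraction principle there is a solution $v^*$ with
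$|v^*-U|\le r_0w$ and $v^*(\tau_0)=s^*U$. For small $r_0$ we have $s^*>0$ and
$\int v^*(0)\ge\frac12\int U\ge\delta$.

By comparison, the solution with datum $sU$, $0\le s\le s^*$, satisfies
$0\le v\le v^*\le Cw$. Its final mass is continuous in $s$, so it equals $m$ for
some $s$. The final mass is strictly increasing in $s$ wherever it is defined,
which gives uniqueness.

\step{Step 3: bounds in terms of $m$.}
The function $\tilde v=e^{\gamma\tau}v$ solves
\[
 \tilde v_\tau=\nabla\cdot\bigl(\nabla\tilde v+\tfrac y2\tilde v\bigr)+V\tilde v,
 \qquad 0\le V\le C\delta^{p-1}\jy^2+Cv^{p-1}.
\]
Its mass is nondecreasing, hence at most $m$. In particular
$\tilde v(\tau_0)\le CmU$, and the local $L^1$--$L^\infty$ estimate gives
$\tilde v\le C_Rm$ for $|y|\le R$. For small $\delta$ and large $R$,
\eqref{eq:Lw} shows that $w$ is a supersolution in $|y|\ge R$. So
$\tilde v\le Cmw$, which completes the first bound.

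For the second, take any sequence of problems with $\delta\to0$ and $m>0$. By the
first bound $V\to0$ locally uniformly. A subsequence of $\tilde v/m$ converges
locally uniformly on $(-\infty,0]\times\R^N$ to a solution $\hat v\le Cw$ of the
equation with $V=0$, of mass one. Then $t^{-N/2}\hat v(\log t,x/\sqrt t)$ solves
the heat equation and tends to a Dirac mass as $t\downarrow0$. So $\hat v=G_1$.
Since $w=o(e^{-|y|^2/8})$ at infinity, the second bound holds for small $\delta$.
\end{proof}

\subsection{Sites and cancellation of moments}

Fix an integer $d>2\beta(1+2N)$. We write $C_d$ for constants that depend only on
$N,p,q,\theta$ and $d$. For an even integer $\Lambda$ and $\eps>0$ put
\[
 \ell_k=\Lambda^{-k},\qquad t_k=\ell_k^2,\qquad H_k=\eps t_k^{-\beta}.
\]
For $k\ge1$, the \emph{cubes of generation $k$} are $\ell_k(j+[0,1)^N)$,
$j\in\mathbb Z^N$. The \emph{sites of generation $k$} are the points whose
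coordinates are all odd multiples of $\ell_k/(2d)$. Each cube contains a grid of
$d^N$ sites. Generation $0$ has the single site $x_0=0$. As $\Lambda$ is even,
\begin{equation}\label{eq:sep}
 |x_j-x_i|\ge\ell_{k(j)}/(2d)\qquad\text{if }i\ne j\text{ and }k(i)\le k(j),
\end{equation}
where $k(i)$ is the generation of $x_i$. For $k=k(i)$ let
$\rho_i(x)=t_k^{-\beta}G_1((x-x_i)/\ell_k)$; its integral is $t_k^\gamma$.

\begin{lemma}\label{lem:mom}
Let $Q$ be a cube of generation $k$ with center $x_Q$, and let
$g\in L^\infty(Q)$. There are numbers $m_i$, one for each site of generation $k$
in $Q$, that are fixed linear combinations of moments of $g$ and satisfy
$|m_i|\le C_dt_k^\beta\|g\|_\infty$, such that $f_Q=g\mathbf 1_Q+\sum m_i\rho_i$
obeys
\[
 |e^{t\Delta}f_Q(x)|\le C_d\|g\|_\infty(t_k/t)^{(N+d)/2}e^{-|x-x_Q|/\sqrt t}
 \qquad(t\ge t_k).
\]
\end{lemma}

\begin{proof}
Rescale so that $t_k=1$. The operator $e^\Delta$ is a bijection on polynomials of
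degree less than $d$, and such a polynomial is zero if it vanishes on the grid.
So the functionals $P\mapsto\int P\rho_i=(e^\Delta P)(x_i)$ span the dual of this
space. Choose the $m_i$ so that $f_Q$ is orthogonal to it. We may then subtract
from $G_t(x-\cdot)$ its Taylor polynomial of degree $d-1$ at $x_Q$. For $t\ge1$
the remainder at $x'$ is at most
$C_dt^{-(N+d)/2}e^{-|x-x_Q|/\sqrt t}|x'-x_Q|^de^{|x'-x_Q|}$. Integrate this
against $|f_Q(x')|$.
\end{proof}

Let $M=\max\{2C_d,4/G_1(0)\}$, with $C_d$ from this lemma.

\subsection{Proof of Theorem~\ref{thm:Lq}}

The parameters are chosen in this order: $\Lambda$ large, $\eta\le1/M$ small,
$\delta$ from Proposition~\ref{prop:core}, $\eps$ small, and an integer $n$
large. The scaling $u\mapsto\lambda^{2\beta}u(\lambda^2t,\lambda x)$ multiplies
$L^q$ norms by $\lambda^{-2\sigma}$, so we may assume $\|u_0\|_q\le\eps$. For each
$\mu\in[-\eps,\eps]$ we construct a solution with $u(1,0)=\mu$. It will be a
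limit of solutions $u_n$ on $[t_{2n},1]$. We write
$[f]_H=\max\{-H,\min\{f,H\}\}$.

\step{Step 1: families of cores.}
Let $\mathcal K$ be the set of families $(\phi_i)$, indexed by the sites of
generations $0,\dots,n$, such that for $k=k(i)$ the function $\phi_i$ is
continuous on $[t_{2n},t_k]\times\R^N$ and
\begin{gather}
 |\phi_i(t,x)|\le C_0t^{-\beta}\min\{1,M\eps(t_k/t)^\gamma\}\,
 w\Bigl(\frac{x-x_i}{\sqrt t}\Bigr),\label{eq:K1}\\
 |e_i(x)|\le\eta MH_ke^{-|x-x_i|^2/(8t_k)},\qquad
 e_i:=\phi_i(t_k)-\Bigl(t_k^{-\gamma}\int\phi_i(t_k)\Bigr)\rho_i .\label{eq:K2}
\end{gather}
With locally uniform convergence of each component, $\mathcal K$ is a nonempty
closed convex subset of a Fr\'echet space. We call a site \emph{alive} at time
$t$ if $t\le t_{k(i)}$. By \eqref{eq:sep} the sites alive at time $t$ are
$\sqrt t/(2d)$-separated, so the sum of their $|\phi_i(t)|$ is at most
$C_dt^{-\beta}$.

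\step{Step 2: the background.}
Given $(\phi_i)\in\mathcal K$, we define numbers $m_i$ and a function $z$ that
solves $z_t-\Delta z=\F(z)$ except for jumps at the times $t_k$. Put
$z_k=z(t_k)$, the value before the jump. On $[t_{2n},t_n]$ let $z$ be the
solution with $z(t_{2n})=[u_0]_{H_n}$. Since $t_nH_n^{p-1}=\eps^{p-1}$, we have
$|z|\le2H_n$ there.

Suppose that $1\le k\le n$ and $|z_k|\le2H_k$. Let $b_k=[z_k]_{H_{k-1}}$, and
apply Lemma~\ref{lem:mom} to $z_k-b_k$ on each cube of generation $k$. This
defines $m_i$ for $k(i)=k$, with $|m_i|\le M\eps$. On $(t_k,t_{k-1}]$ let $z$ be
the solution that starts from
\[
 z_k+\sum_{k(i)=k}(m_i\rho_i+e_i)=b_k+c_k,\qquad
 c_k:=\sum_Qf_Q+\sum_{k(i)=k}e_i ,
\]
and let $\zeta_k$ be the solution that starts from $b_k$. We have
$|c_k|\le C_dH_k$ and $t_{k-1}H_k^{p-1}=\Lambda^2\eps^{p-1}$. For small $\eps$,
comparison with the ODE gives $|z|\le C_dH_k$ and $|\zeta_k|\le\frac32H_{k-1}$ on
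this interval. Lemma~\ref{lem:basic}(b) and Duhamel's formula then give
\begin{equation}\label{eq:zdiff}
 \bigl|z(t)-\zeta_k(t)-e^{(t-t_k)\Delta}c_k\bigr|
 \le C_d\Lambda^2\eps^{p-1}e^{(t-t_k)\Delta}|c_k| .
\end{equation}
Summing the bound of Lemma~\ref{lem:mom} over $Q$ and using \eqref{eq:K2}, we
obtain
\begin{equation}\label{eq:eta1}
 \|z_{k-1}-\zeta_k(t_{k-1})\|_\infty\le\eta_1H_{k-1},\qquad
 \eta_1:=C_d\Lambda^{2\beta}(\Lambda^{-d}+\eta+\Lambda^2\eps^{p-1}).
\end{equation}
By the choice of $d$, our order of parameters makes $\Lambda^{4\beta N}\eta_1$ as
small as we wish. In particular $|z_{k-1}|\le2H_{k-1}$, and the recursion
continues. At the end define $m_0$ by
\begin{equation}\label{eq:m0}
 z_0(0)+m_0G_1(0)+e_0(0)=\mu .
\end{equation}
Then $|m_0|\le4\eps/G_1(0)\le M\eps$. Throughout,
$|z|\le C_d\Lambda^{2\beta}\eps t^{-\beta}$.

\step{Step 3: the fixed point.}
Enumerate each generation. Write $j\prec i$ if $k(j)>k(i)$, or if $k(j)=k(i)$ and
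$j$ precedes $i$. For $t_{2n}\le t\le t_{k(i)}$ put
\[
 B_i(t)=z(t)+\sum_{j\prec i,\ j\text{ alive at }t}\phi_j(t).
\]
Let $y=(x-x_i)/\sqrt t$, $y_j=(x_j-x_i)/\sqrt t$ and $a=\min\{1,\beta/\gamma\}$.
For $j\prec i$, \eqref{eq:sep} gives $t_{k(j)}/t\le4d^2|y_j|^2$. Hence
\[
 \min\{1,M\eps(t_{k(j)}/t)^\gamma\}\le C_d\eps^a|y_j|^{2a\gamma}
 \le C_d\eps^a\jy^{2\beta}\langle y-y_j\rangle^{2\beta}.
\]
Summing \eqref{eq:K1} over the separated points $y_j$, we find for small $\eps$
\[
 t^\beta|B_i|\le C_d(\Lambda^{2\beta}\eps+\eps^a)\jy^{2\beta}\le\delta\jy^{2\beta}.
\]
So Proposition~\ref{prop:core} applies in the variables $y$ and
$\tau=\log(t/t_{k(i)})$, with $B=t^\beta B_i$, $m=m_i$ and
$\tau_0=\log(t_{2n}/t_{k(i)})\le-2n\log\Lambda$. Its solution $v$ defines
$\widehat\phi_i=t^{-\beta}v$, and the family $(\widehat\phi_i)$ belongs to
$\mathcal K$.

For each $i$, the functions $\widehat\phi_i$ solve heat equations with uniformly
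bounded sources, and their data are bounded multiples of one smooth function. So
the map $(\phi_i)\mapsto(\widehat\phi_i)$ has relatively compact range. It is
also continuous. Indeed, along a convergent sequence in $\mathcal K$, dominated
convergence and Lemma~\ref{lem:basic}(b) show that the $m_i$ converge and that
$z$ and the $B_i$ converge boundedly and pointwise. Every limit point of
$\widehat\phi_i$ then solves the limiting problem \eqref{eq:core}, whose solution
is unique. The Schauder--Tychonoff theorem gives a fixed point.

At the fixed point $\phi_i(t_{k(i)})=m_i\rho_i+e_i$. Hence
\[
 u_n(t):=z(t)+\sum_{i\text{ alive at }t}\phi_i(t)
\]
has no jumps. The sources $\F(z)$ and $\F(B_i+\phi_i)-\F(B_i)$ telescope, one
generation at a time, to $\F(u_n)$. Thus $u_n$ is a bounded solution on
$[t_{2n},1]$. It satisfies $|u_n|\le Ct^{-\beta}$, and $u_n(1,0)=\mu$ by
\eqref{eq:m0}. From now on $C$ may depend on all parameters except $n$ and $k$.

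\step{Step 4: counting the cores.}
Call a cube of generation $k$ \emph{active} if $|z_k|>H_{k-1}$ somewhere in it,
and let $\nu_k$ be the total volume of the active cubes. In the other cubes
$m_i=0$, so $f_Q$, $\phi_i$ and $e_i$ vanish. The proof of \eqref{eq:eta1},
carried out in $L^1$, therefore gives
\begin{equation}\label{eq:eta1L1}
 \|c_k\|_1\le C_dH_k\nu_k,\qquad
 \|z_{k-1}-\zeta_k(t_{k-1})\|_1\le\eta_1H_{k-1}\nu_k ,
\end{equation}
if the constant in $\eta_1$ is taken large enough. Put $r=p+q-1$ and
\[
 D_k=H_{k-1}^{1-p}\int|b_k|^r\quad(1\le k\le n),\qquad D_0=1 .
\]
On $[t_k/2,t_k]$ the function $z$ solves the equation and
$|z|\le C_dH_{k+1}=C_d\Lambda^{4\beta}H_{k-1}$. Thus
$|\nabla z_k|\le C_d\Lambda^{4\beta}H_{k-1}/\ell_k$. It follows that
$|b_k|\ge H_{k-1}/2$ on a fraction at least $\Lambda^{-4\beta N}/C_d$ of each
active cube. Hence
\begin{equation}\label{eq:nu}
 H_{k-1}^q\nu_k\le C_d\Lambda^{4\beta N}D_k .
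\end{equation}
By induction, all $z_k$ lie in $L^q$ and all $\nu_k$ are finite.

Since $q>1$, we can fix $\kappa=\kappa(p,q)\in(0,1)$ so that
\[
 \Psi_k(s)=|s|^q-\kappa H_k^{1-p}|s|^r
\]
is convex and at least $\frac12|s|^q$ on $[-2H_k,2H_k]$. There it increases with
$|s|$, and $|\Psi_k'(s)|\le q|s|^{q-1}$. Let $\zeta$ be a solution with datum
$b\in L^q$, $|b|\le H_k$, and let $\Psi$ be $\Psi_k$ or $|\cdot|^q$. We claim that
\begin{equation}\label{eq:Psi}
 \int\Psi(\zeta(t))\le\int\Psi(b)+2^rq\,\eps^{p-1}H_k^{1-p}\int|b|^r
 \qquad(0\le t\le t_k).
\end{equation}
Indeed, $|\zeta|\le2e^{t\Delta}|b|$, so
$\|\zeta(t)-e^{t\Delta}b\|_{r/p}\le t_k(2\|b\|_r)^p$. By convexity,
\[
 \Psi(\zeta)\le\Psi(e^{t\Delta}b)+q|\zeta|^{q-1}|\zeta-e^{t\Delta}b| .
\]
The inequalities of Jensen and H\"older now give \eqref{eq:Psi}.

Let $I_k=\int\Psi_k(z_k)$. For small $\eps$, \eqref{eq:Psi} gives
$I_n\le\|u_0\|_q^q$. Since $H_k^{1-p}=\Lambda^{-2}H_{k-1}^{1-p}$ and
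$|b_k|\le|z_k|$,
\[
 \int\Psi_{k-1}(b_k)=\int\Psi_k(b_k)-\kappa(1-\Lambda^{-2})D_k
 \le I_k-\tfrac34\kappa D_k .
\]
Combining this with \eqref{eq:eta1L1}, \eqref{eq:nu} and \eqref{eq:Psi}, we obtain
\begin{align*}
 I_{k-1}&\le\int\Psi_{k-1}(\zeta_k(t_{k-1}))+2^{q-1}q\,\eta_1H_{k-1}^q\nu_k\\
 &\le I_k-\bigl(\tfrac34\kappa-2^rq\eps^{p-1}-C_d\Lambda^{4\beta N}\eta_1\bigr)D_k
 \le I_k-\tfrac12\kappa D_k .
\end{align*}
Therefore
\begin{equation}\label{eq:sumD}
 I_k\le\|u_0\|_q^q\quad(0\le k\le n),\qquad
 \sum_{k=1}^nD_k\le\frac2\kappa\|u_0\|_q^q .
\end{equation}

\step{Step 5: bounds in $L^q$.}
Generation $j\ge1$ has at most $d^N\nu_j\ell_j^{-N}$ nonzero cores. By
\eqref{eq:K1}, \eqref{eq:sep} and \eqref{eq:nu},
\begin{equation}\label{eq:coreLq}
 \Bigl\|\sum_{k(i)=j}\phi_i(t)\Bigr\|_q
 \le Ct^{-\beta}\bigl((t/t_j)^{N/2}\nu_j\bigr)^{1/q}
 \le C(t/t_j)^\sigma D_j^{1/q}\qquad(t\le t_j).
\end{equation}
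The final bound also holds for $j=0$. Taking $t=t_{2n}$ we see that
$u_n(t_{2n})\to u_0$ in $L^q$.

Let $t_k<t\le t_{k-1}$ with $1\le k\le n$. By \eqref{eq:Psi},
$\|\zeta_k(t)\|_q^q\le I_k+CD_k$. By \eqref{eq:zdiff}, \eqref{eq:eta1L1} and
\eqref{eq:nu}, $\|z(t)-\zeta_k(t)\|_q\le2\|c_k\|_q\le CD_k^{1/q}$. With
\eqref{eq:sumD} and \eqref{eq:coreLq} this gives
\begin{equation}\label{eq:unLq}
 \|u_n(t)\|_q\le\|u_0\|_q+C\sum_{j=0}^k\Lambda^{-2\sigma(k-j)}D_j^{1/q}.
\end{equation}
Finally $u_n(1)=z_0+\phi_0(1)$, and so
\begin{equation}\label{eq:final}
 \|u_n(1)\|_q+\|u_n(1)\|_\infty\le C_d\eps .
\end{equation}

\step{Step 6: the limit.}
Along a subsequence, $u_n$ converges locally uniformly on $(0,1]\times\R^N$ to a
classical solution $u$, and each $D_j$ converges. The limit satisfies
$|u|\le Ct^{-\beta}$, $u(1,0)=\mu$, \eqref{eq:unLq} and \eqref{eq:final}. In
particular $u\in C((0,1];L^q)$. The limiting $D_j$ are summable by
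\eqref{eq:sumD}, so \eqref{eq:unLq} gives
$\limsup_{t\downarrow0}\|u(t)\|_q\le\|u_0\|_q$.

Let $s=\max\{1,q/p\}$ and $b=\beta(p-q)_+<1$. The bounds in $L^q$ and $L^\infty$
give $\|\F(u_n(t))\|_s\le Ct^{-b}$. By Duhamel's formula and Fatou's lemma,
$\|u(t)-e^{t\Delta}u_0\|_s\le Ct^{1-b}$. Hence $u(t)\rightharpoonup u_0$ in
$L^q$ as $t\downarrow0$. Since $L^q$ is uniformly convex, the convergence is
strong.

By \eqref{eq:final}, $\|e^{t\Delta}|u(1)|\|_\infty\le C_d\eps(1+t)^{-\beta-\sigma}$.
For small $\eps$, Lemma~\ref{lem:basic}(a) continues $u$ to all $t\ge1$, with
$|u|\le Ct^{-\beta}$. Different values of $\mu$ give different solutions.\qed

\section{The energy obstruction}\label{sec:obs}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Let $q\ge p+1$, and let $u$ be an $L^q$-solution on $[0,T]$ with
$u_0\in H^1\cap L^q$.

\step{Step 1: convergence of the gradient.}
Let $\varphi(x)=e^{-\langle x\rangle}$ and $\xi=u-e^{t\Delta}u_0$. For $t>0$,
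\[
 \frac12\frac d{dt}\int\xi^2\varphi+\int|\nabla\xi|^2\varphi
 =\frac12\int\xi^2\Delta\varphi+\int\F(u)\xi\varphi .
\]
As $t\downarrow0$ we have $\xi\to0$ in $L^q$, hence in $L^{p+1}(\varphi\,dx)$ and
$L^2(\varphi\,dx)$. Since $|\Delta\varphi|\le C\varphi$, the right-hand side tends
to zero. So $\int_0^t\!\int|\nabla\xi|^2\varphi=o(t)$, and there are
$t_j\downarrow0$ with $\nabla u(t_j)\to\nabla u_0$ in $L^2(\varphi\,dx)$.

\step{Step 2: the weighted energy.}
For $0\le t<b<T$ put $\lambda=b-t$ and
\[
 E_b(t)=\lambda^{2\beta+1}\int\Bigl(\frac12|\nabla u|^2+\frac\beta{2\lambda}u^2
 -\frac{|u|^{p+1}}{p+1}\Bigr)G_\lambda\,dx .
\]
Let $V(s,y)=\lambda^\beta u(t,\sqrt\lambda\,y)$ with $s=-\log\lambda$. For $t>0$
the identity of Giga and Kohn \cite{GK} reads $dE_b/ds=-\int V_s^2G_1\,dy$. Since
$u$ and $\nabla u$ are bounded near $t=b$, both $E_b$ and $V$ tend to zero as
$t\uparrow b$. By Step~1, $E_b(t_j)\to E_b(0)$. Hence
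\begin{equation}\label{eq:GK}
 E_b(0)=\int_{-\log b}^\infty\int V_s^2G_1\,dy\,ds\ge0\qquad(0<b<T).
\end{equation}

\step{Step 3: conclusion.}
If $u_0=0$, then \eqref{eq:GK} gives $V_s\equiv0$. So $V\equiv0$ and $u\equiv0$.
Next, since $q<q_c$, we can choose $a$ with $2\beta<a<N/q$. Let
$u_0=\chi|x|^{-a}$, where $0\le\chi\in C_c^\infty$ equals one near $0$. Then
$2a+2<a(p+1)<N$, so $u_0\in H^1\cap L^q$. For small $b$,
\[
 b^{-2\beta-1}E_b(0)\le Cb^{-a-1}-cb^{-a(p+1)/2}<0 .
\]
By \eqref{eq:GK}, this datum has no solution.
\end{proof}

\section{Further remarks and comparison with earlier work}\label{sec:lit}

Table~\ref{tab} lists the closest nonuniqueness results.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Work & Exponent & Space & Data\\
\midrule
Haraux--Weissler \cite{HW} & $p_F<p<p_S$ & $1\le q<q_c$ & $u_0=0$\\
Cazenave et al.\ \cite{CDNW1,CDNW2} & $p_F<p<p_S$ & $1\le q<q_c$
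 & $c|x-x_0|^{-2\beta}$ near a point\\
Glogi\'c et al.\ \cite{GHLL} & $N\ge3$, $p_F<p<p_{JL}$ & $1\le q<q_c$
 & particular singular data\\
Torebek \cite{To1} & $p=p_F$ & $q=1$ & $0$ on $\R^N$; bounded data on bounded $\Omega$\\
\midrule
Theorem~\ref{thm:L1} & $p\ge p_F$ & $q=1$ & all data, global in time\\
Theorem~\ref{thm:Lq} & $p_F<p<p_S$ & $1<q<q_c$ & all data on $\R^N$, global in time\\
\bottomrule
\end{tabular}
\medskip
\caption{Nonuniqueness of solutions that are bounded for $t>0$. Here $p_{JL}$ is
the Joseph--Lundgren exponent.}\label{tab}
\end{table}

\subsection{The doubly critical case}
Theorem~\ref{thm:L1} extends the nonuniqueness statement of
\cite[Theorem~1.8]{To1} to all data, all $p\ge p_F$ and all times.
Corollary~\ref{cor:class} replaces the rate $(t\log\frac1t)^{-N/2}$ of
\cite[Theorem~1.2]{To1} by any rate satisfying \eqref{eq:div}. In particular
there are positive solutions with zero trace and
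$\|u(t)\|_\infty=o((t\log\frac1t)^{-N/2})$. So the Gaussian localization in the
rigidity theorem \cite[Theorem~1.5]{To1} cannot be weakened to a vanishing $L^1$
trace. On the other hand, \cite{To1} gives exact asymptotics at prescribed
points, which our method does not.

\subsection{Other exponents}
Cazenave, Dickstein, Naumkin and Weissler \cite{CDNW1,CDNW2} found, for data with
a homogeneous singularity, that a sign-changing solution can exist when no
nonnegative one does. Nonuniqueness for every datum was known at
$p=q=N/(N-2)$, by Matos and Terraneo \cite{MT}. Their additional solutions lie
outside the class of Definition~\ref{def:sol}, in which that problem is well
posed. Theorem~\ref{thm:obs} says nothing about solutions that are singular at
positive times.

\subsection{Origin of the methods}
The growth of small masses across many parabolic scales is the classical
mechanism of blow-up at $p_F$ \cite{W81}, and it also drives \cite{To1,To2}. The
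set in Lemma~\ref{lem:amp} is a Frostman-type construction. Replacing a function
by many small objects is familiar from homogenization \cite{CM}. The repeated
reduction of a defect at ever finer scales follows the pattern of convex
integration \cite{DS}, although here the defect lies only in the datum and each
iterate is an exact solution. A cascade from fine to coarse scales was used by
Coiculescu and Palasek \cite{CP} to prove nonuniqueness for the Navier--Stokes
equations. Lemma~\ref{lem:zeromass} is a simple case of the invariant manifolds
studied in \cite{Wa}.

\appendix
\section{Auxiliary estimates}

\subsection{Bounded solutions}

A bounded datum has a unique maximal bounded mild solution. It is classical for
$t>0$, obeys the comparison principle, and continues as long as it stays bounded.
It is continuous in $L^q$ if the datum lies in $L^q$, $1\le q<\infty$. See
\cite{QS}.

\begin{lemma}\label{lem:basic}
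\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f\in L^\infty$ and
$\int_0^T\|S(t)|f|\|_\infty^{p-1}dt\le\beta(1-2^{1-p})$, then the solution with
datum $f$ exists on $[0,T]$ and $|u(t)|\le2S(t)|f|$.
\item Any two bounded solutions satisfy
\[
 |u(t)-v(t)|\le\exp\Bigl(p\int_0^t\max\{\|u\|_\infty,\|v\|_\infty\}^{p-1}ds\Bigr)
 S(t)|u(0)-v(0)| .
\]
\item Let $v\in\B_T$ and $\tau_a\to0$. Let $v_a$ be solutions such that
$v_a(\tau_a)$ is bounded in $L^\infty$ and $\|v_a(\tau_a)-v(\tau_a)\|_1\to0$. For
small $a$ they exist and are uniformly bounded on $[\tau_a,T]$, and there
$|v_a(t)-v(t)|\le CS(t-\tau_a)|v_a(\tau_a)-v(\tau_a)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is due to Weissler \cite{W81}: the function
\[
 \Bigl(1-(p-1)\int_0^t\|S(s)|f|\|_\infty^{p-1}ds\Bigr)^{-\beta}S(t)|f|
\]
is a supersolution. Part (b) is the maximum principle for the linear equation
satisfied by $u-v$. For (c), let $K\ge1$ bound $|v|$ and $|v_a(\tau_a)|$. By (a),
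$|v_a|\le2K$ for a fixed time $T_2>0$ after $\tau_a$. As long as $|v_a|\le3K$,
the stated inequality follows from (b). Its right-hand side tends to zero
uniformly for $t\ge\tau_a+T_2$, so the value $3K$ is never reached.
\end{proof}

\subsection{Decaying solutions at the Fujita exponent}

Let $\Omega=\R^N$ and $p=p_F$. For $t\ge1$ put
\[
 \|f\|_{(t)}=t^{N/2}\|f\|_\infty+\int\bigl(1+|x|/\sqrt t\bigr)|f|\,dx .
\]

\begin{lemma}\label{lem:zeromass}
There are $\delta_1,C>0$ and a continuous real function $\mu$ on the ball
$\|f\|_{(1)}<\delta_1$, with $\mu(0)=0$, such that the solution with
$y(1)=f-\mu(f)G_1$ is global and $\|y(t)\|_{(t)}\le Ct^{-1/2}$. If $f\ne f'$ lie
in this ball, $\mu(f)=0$ and $\pm(f'-f)\ge0$, then $\pm\mu(f')>0$.
\end{lemma}

\begin{proof}
Let $Q_sf=f-(\int f)G_s$. We have
\[
 \|e^{(t-s)\Delta}Q_sf\|_{(t)}\le C(s/t)^{1/2}\|f\|_{(s)}\qquad(1\le s\le t).
\]
This is clear for $t\le2s$. For $t\ge2s$ it follows from $\int Q_sf=0$ and
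$\|G_{t-s}(\cdot-x)-G_{t-s}\|_{(t)}\le C|x|/\sqrt t$. Since $N(p-1)/2=1$, we also
have
\[
 \|\F(f)-\F(f')\|_{(t)}\le\frac pt\max\{\|f\|_{(t)},\|f'\|_{(t)}\}^{p-1}
 \|f-f'\|_{(t)} .
\]
Consider the equation
\[
 y(t)=e^{(t-1)\Delta}Q_1f+\int_1^te^{(t-s)\Delta}Q_s\F(y(s))\,ds
 -G_t\int_t^\infty\!\!\int\F(y)\,dx\,ds .
\]
As $\int_1^\infty s^{-(p+1)/2}ds<\infty$, its right-hand side is a contraction on
a small ball for the norm $\sup_{t\ge1}t^{1/2}\|y(t)\|_{(t)}$. The fixed point
depends continuously on $f$ and solves $y_t-\Delta y=\F(y)$. It has the stated
datum, with $\mu(f)=\int f+\int_1^\infty\!\int\F(y)$.

Suppose that $\mu(f)=0$, $f'\ge f$, $f'\ne f$ and $\mu(f')\le0$. The
corresponding solutions satisfy $y'\ge y$, so $\int(y'-y)\,dx$ is positive and
nondecreasing. This is impossible, since both solutions tend to zero in $L^1$.
The other sign is symmetric.
\end{proof}

\end{document}
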